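\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\hz}{\hat{z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Insert}{\mathsf{Insert}}
\newcommand{\Halve}{\mathsf{HalveError}}

\title{Linear-Space Streaming Matching in General Graphs\\ in $O(\sqrt{\log n}/\eps)$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

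\begin{document}
\maketitle

\begin{abstract}
We give a deterministic streaming algorithm that finds a $(1-\eps)$-approximate maximum cardinality matching of an arbitrary $n$-vertex graph in $O(\eps^{-1}\min\{\sqrt{\log n},\eps^{-1}\})$ passes and $O(n)$ words of space, for every $\eps$. Assadi, Jambulapati, Jin, Sidford and Tian obtained this space bound for bipartite graphs with $O(\eps^{-1}\log n\log\eps^{-1})$ passes. We remove the bipartiteness hypothesis and lower the number of passes. The main tool is a way to maintain near-optimal odd-set duals under edge insertions, in linear space, so that both their values and their odd sets change little in total.
\end{abstract}

\section{Introduction}

We consider maximum cardinality matching (MCM) in the semi-streaming model \cite{FKMSZ05}. The edges of an $n$-vertex graph, not necessarily bipartite, arrive in an arbitrary order. We want a matching of at least $1-\eps$ times the maximum size, using little memory and few passes.\footnote{Space is counted in words of $\Theta(\log n)$ bits, and $\tO$ suppresses factors polylogarithmic in $n$.}

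For bipartite graphs, two algorithms work in $O(n)$ space whatever the value of $\eps$. The auction of Assadi, Liu and Tarjan \cite{ALT21} takes $O(\eps^{-2})$ passes, and the algorithm of Assadi, Jambulapati, Jin, Sidford and Tian \cite{AJJST22} takes $O(\eps^{-1}\log n\log\eps^{-1})$ passes. For general graphs, $O(\eps^{-1}\log n/\log\log n)$ passes suffice \cite{AG18,Ass25}, and so do $O(\eps^{-2})$ passes \cite{Che26,Ter26}. However, the space of all four general-graph algorithms grows polynomially with $\eps^{-1}$, so their bounds are $\tO(n)$ only when $\eps^{-1}$ is polylogarithmic.

The linear-space algorithms rely on the fact that a dual solution for bipartite matching is a vector of $n$ vertex prices. In a general graph the dual also has a variable for each odd set of vertices, and the relevant sets are not known in advance. This leads to the following question.

\begin{quote}
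\centering\emph{Can matchings in general graphs be $(1-\eps)$-approximated in $\tO(\eps^{-1})$ passes, with near-linear space that does not depend on $\eps$?}
\end{quote}

We show that they can, deterministically and in $O(n)$ space. The number of passes is $O(\eps^{-1}\sqrt{\log n})$, which improves on \cite{AJJST22} even for bipartite graphs.

\subsection{Problem setup}

\begin{definition}[Streaming graph model]
The input is a simple graph $G=(V,E)$ with $V=\{1,\dots,n\}$ and $m=|E|\ge1$. In one \emph{pass} the algorithm sees each edge once, in an arbitrary order. Its \emph{space} is the largest number of words in use at any time, including during computation between passes.
\end{definition}

We write $\nu(H)$ for the size of a maximum matching of a graph $H$, and $\nu^*=\nu(G)$. A matching of $G$ is \emph{$(1-\eps)$-approximate} if it has at least $(1-\eps)\nu^*$ edges. We assume $\eps\ge 1/n$, since $\eps=1/n$ already forces a maximum matching.

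\subsection{Our results}

\begin{theorem}[Approximate MCM in general graphs]\label{thm:main}
For every graph $G$ and every $\eps\in(0,1)$, a $(1-\eps)$-approximate matching can be computed deterministically with
\[
O\!\left(\min\left\{\frac{\sqrt{\log n}}{\eps},\ \frac1{\eps^2}\right\}\right)\text{ passes},
\]
$O(n)$ space, and polynomial time.
\end{theorem}

The space bound matches the size of the output in the worst case. Table~\ref{tab} compares the theorem with earlier work. In the $O(\eps^{-2})$-pass regime, it reduces the space needed for general graphs from $O(n\eps^{-2})$ to $O(n)$.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Reference & Graphs & Passes & Space\\
\midrule
\cite{ALT21} & bipartite & $O(\eps^{-2})$ & $O(n)$\\
\cite{AJJST22} & bipartite & $O(\eps^{-1}\log n\log\eps^{-1})$ & $O(n)$\\
\cite{AG18,Ass25} & general & $O(\eps^{-1}\log n/\log\log n)$ & $n\cdot\poly(\log n,\eps^{-1})$\\
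\cite{Che26,Ter26} & general & $O(\eps^{-2})$ & $O(n\eps^{-2})$\\
Theorem~\ref{thm:main} & general & $O(\eps^{-1}\min\{\sqrt{\log n},\eps^{-1}\})$ & $O(n)$\\
\bottomrule
\end{tabular}
\caption{Streaming algorithms for $(1-\eps)$-approximate MCM.}\label{tab}
\end{table}

The result has three limitations. Its running time is polynomial, whereas \cite{AJJST22} spends near-linear time per pass. It does not cover edge weights, which \cite{AG18,Ass25,Che26} allow. Finally, we do not claim that the number of passes is optimal. Our analysis pays a constant for each vertex that joins an odd set, and this keeps it from going below $\eps^{-1}$ passes.

\subsection{Our techniques}

\textbf{Edge weights against a stored subgraph.}
We store a subgraph with $O(n)$ edges and keep an implicit weight on every edge of $G$. In each round, a near-optimal dual solution of the stored graph raises the weights of the edges it fails to cover, and the weights determine which edges are stored next. This is the multiplicative-weights scheme of \cite{AG18,Ass25}. Those algorithms choose edges by sampling, which costs at least $n/\eps$ space. We instead use cycle cancelling, as in \cite{AJJST22}, to obtain $O(n)$ edges with exactly the same weighted degrees. Such a summary evaluates every vector of vertex prices without error. It says nothing about odd sets that were unknown when it was made.

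\medskip\noindent
\textbf{Odd sets that rarely change.}
We take the odd sets from the Gallai--Edmonds decomposition of the stored graph. While edges are inserted and the matching number stays the same, these sets only grow and merge. An augmentation may destroy many of them. We therefore use a set only when a suitable random maximum matching misses each of its vertices with probability $\Omega(\eps)$, and we retain edges that certify such probabilities. An augmentation uses up two units of this probability in total. Hence $O(\eps\nu^*)$ augmentations destroy sets of total size $O(\nu^*)$. This bounds the error caused by new sets, and it lets us store every set ever used in $O(n)$ words. The idea of giving each odd set a reserve proportional to its size comes from OpenAI's sequential matching algorithm \cite{OAI26}. Our potential function and its analysis are self-contained.

\medskip\noindent
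\textbf{Prices that move slowly.}
The dual values come from the most uniform way in which a random maximum matching can miss vertices. This is a lexicographically optimal base in the sense of Fujishige \cite{Fuj80}, and is related to the matching skeleton of \cite{GKK12}. We prove that the squared Euclidean distances between consecutive price vectors sum to $O(\nu^*)$. Terao \cite{Ter26} also uses a quadratic potential on prices and stores a matching of violated edges in each round. Chen \cite{Che26} also regularizes only the vertex duals.

\medskip\noindent
\textbf{Large steps.}
Since prices move slowly, the current dual predicts the next one, and we can use optimistic updates \cite{RS13}. With step size $\eta$, the total error over all rounds is $O(\nu^*(\eta+\eta^{-1}\log n))$. Steps larger than $1$ are safe because a greedy cover first reduces all violations to $O(1/\eta)$, at a cost that is again charged to the movement of the dual. Taking $\eta\approx\sqrt{\log n}$ gives the first bound of Theorem~\ref{thm:main}, and $\eta\approx\eps^{-1}$ gives the second.

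\subsection{Previous work}

\textbf{Bipartite graphs.}
Multi-pass algorithms for matching begin with \cite{FKMSZ05}; see \cite{AJJST22} for the subsequent history. The algorithm of \cite{AJJST22} solves a box-simplex game. The later solver of Jambulapati and Tian \cite{JT23} avoids the inner loop responsible for its $\log\eps^{-1}$ factor. We therefore regard $O(\eps^{-1}\log n)$ passes as the benchmark for that approach.

\medskip\noindent
\textbf{General graphs.}
McGregor \cite{McG05} gave the first $(1-\eps)$-approximation, with $(1/\eps)^{O(1/\eps)}$ passes. Augmenting-path methods reduced this to $O(\eps^{-19})$ \cite{FMU22}, $O(\eps^{-6})$ \cite{MMSS25} and $O(\eps^{-4})$ \cite{IKY25}. Terao \cite{Ter26} and Chen \cite{Che26} then reached $O(\eps^{-2})$ by optimization methods, the latter in $O(\nu^*\eps^{-2})$ words. A linear dependence on $\eps^{-1}$ was first obtained by Ahn and Guha \cite{AG18}, and Assadi \cite{Ass25} gave a much simpler algorithm with $\tO(n/\eps)$ space.

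\medskip\noindent
\textbf{Lower bounds.}
In one pass, the ratio $1/2$ of the greedy algorithm is optimal \cite{AJX26}. For constant $\eps$, a $(1-\eps)$-approximation needs $\Omega(\log\eps^{-1})$ passes; see \cite{AS23} for a conditional proof and \cite{LNNS26} for an unconditional one.

\section{Preliminaries}

\textbf{General notation.}
For a real $t$, let $t_+=\max\{t,0\}$ and $t_-=\max\{-t,0\}$. Scalar functions act on vectors entrywise. For $y\in\R^V$ and $S\subseteq V$, let $y(S)=\sum_{v\in S}y_v$. An edge is a set of two vertices, so $y(uv)=y_u+y_v$. For a function $b$ on pairs of vertices and a set $M$ of pairs, let $b(M)=\sum_{e\in M}b(e)$.

\medskip\noindent
\textbf{Graphs.}
All graphs have vertex set $V$ and are identified with their edge sets. A matching $M$ covers the vertex set $V(M)$ and \emph{exposes} the other vertices. For a graph $H$, let $D(H)$ be the set of vertices exposed by some maximum matching. Let $A(H)$ be the set of their neighbors outside $D(H)$, and let $C(H)$ be the rest of $V$. We call the connected components of $H[D(H)]$, including single vertices, the \emph{blossoms} of $H$. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching. We use two classical results; see \cite{LP86}.

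\begin{fact}[Gallai--Edmonds]\label{fact:ge}
Every blossom induces a factor-critical graph, and so has odd size. Every maximum matching of $H$ consists of a perfect matching of $C(H)$, a matching inside each blossom that misses exactly one of its vertices, and a matching of all of $A(H)$ into distinct blossoms.
\end{fact}

\begin{fact}[Lov\'asz]\label{fact:ear}
A graph is factor-critical if and only if it has an ear decomposition, starting from one vertex, in which every ear has an odd number of edges.
\end{fact}

An edge-minimal factor-critical graph has no ear of length one. So on $k$ vertices it has at most $\frac32(k-1)$ edges.

\medskip\noindent
\textbf{Computation model.}
Sections~\ref{sec:dual} and~\ref{sec:mcm} treat real arithmetic as exact. Appendix~\ref{app} shows that $O(\log n)$-bit numbers suffice, and that all computation on stored graphs takes polynomial time and $O(n)$ space.

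\section{Stable odd-set duals in low space}\label{sec:dual}

This section does not use the stream. We associate a dual solution with every graph, and show that it changes little when edges are inserted and the graph is sparsified again. The guarantees are collected in Proposition~\ref{prop:stable}. Throughout, $L\ge4$ is an integer parameter.

\subsection{Exposure vectors}

The \emph{exposure vector} of a random maximum matching of $H$ lists the probability that each vertex is exposed. Let $\Q(H)$ be the polytope of all exposure vectors. The entries of each sum to $n-2\nu(H)$.

An \emph{assignment} for $\sigma\in\R^V$ is a nonnegative flow $f$ on the edges of $H$ from $A(H)$ to $D(H)$, in which each vertex of $A(H)$ sends one unit and each blossom $B$ receives $1-\sigma(B)$.

\begin{lemma}\label{lem:assign}
A vector $\sigma$ is in $\Q(H)$ if and only if it is nonnegative, vanishes outside $D(H)$, and has an assignment.
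\end{lemma}
\begin{proof}
If $\sigma$ is the exposure vector of $M$, then $f_e=\Pr[e\in M]$ is an assignment by Fact~\ref{fact:ge}.

Conversely, contract the blossoms. An assignment becomes a fractional bipartite matching that saturates $A(H)$, so it is the mean of a random matching of $A(H)$ into distinct blossoms. Blossom $B$ is unused with probability $\sigma(B)$. In that event, choose $v\in B$ with probability $\sigma_v/\sigma(B)$ and leave it exposed. Match the remaining vertices of each blossom by factor-criticality, and add a perfect matching of $C(H)$. This is a random maximum matching with exposure vector $\sigma$.
\end{proof}

Let $\rho^H$ be the point of $\Q(H)$ of least Euclidean norm.

\begin{lemma}\label{lem:rho}
The vector $\rho=\rho^H$ has the following properties.
\begin{enumerate}
\item[(a)] It is constant on each blossom.
\item[(b)] If an assignment for $\rho$ sends positive flow from $u\in A(H)$ to $w$, then $\rho_w\ge\rho_{w'}$ for every neighbor $w'\in D(H)$ of $u$.
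\item[(c)] For all $\theta\ge0$ and $\sigma\in\Q(H)$, some $\tau\in\Q(H)$ has $\tau_v=\rho_v$ when $\rho_v>\theta$, and $\tau_v\ge\sigma_v$ otherwise.
\item[(d)] Its support is $D(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Averaging $\rho$ over a blossom keeps every assignment valid, and lowers the norm unless $\rho$ is already constant there.

(b) Suppose $\rho_w<\rho_{w'}$. Move a small amount $t$ of flow from $uw$ to $uw'$, add $t$ to $\rho_w$, and subtract $t$ from $\rho_{w'}$. This gives a point of $\Q(H)$ of smaller norm.

(c) Call a blossom \emph{high} if $\rho>\theta$ on it, and call a vertex of $A(H)$ high if it has a neighbor in a high blossom. Let the high vertices of $A(H)$ follow an assignment for $\rho$, and let the others follow one for $\sigma$. By (b), the former send flow only to high blossoms. The latter have no neighbors there. So each high blossom receives the same flow as under $\rho$, and each other blossom receives at most what it does under $\sigma$. Lemma~\ref{lem:assign} gives $\tau$.

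(d) Apply (c) with $\theta=0$. Since $\tau$ and $\rho$ have the same sum, $\tau$ vanishes wherever $\rho$ does, and hence so does $\sigma$. As $\sigma$ was arbitrary, no such vertex is in $D(H)$.
\end{proof}

\subsection{The dual solution and its movement}

Let $\psi(t)=\min\{1,(Lt-1)_+\}$. This function is nondecreasing and $L$-Lipschitz. It is $0$ for $t\le1/L$ and $1$ for $t\ge2/L$. Define $z^H\in[-1,1]^V$ by
\[
z^H_v=\begin{cases}
\psi(\rho^H_v) & v\in D(H),\\
-\max\{\psi(\rho^H_w): w\in D(H),\ vw\in H\} & v\in A(H),\\
0 & v\in C(H).
\end{cases}
\]
Thus $(z^H)_+=\psi(\rho^H)$. A blossom is \emph{heavy} if it has at least three vertices and $\rho^H>1/L$ on it.

The \emph{parts} of $H$ are its blossoms and the single vertices outside $D(H)$. Call $y\in[-1,1]^V$ \emph{admissible} if it is constant and nonnegative on each blossom, and write $y_P$ for its value on part $P$. Define
\[
\Sigma^H(y)=\sum_{\text{parts }P}y_P,\qquad
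b^H_y(uv)=\begin{cases}0&\text{if $u,v$ lie in one blossom of $H$},\\ y_u+y_v&\text{otherwise}.\end{cases}
\]
The function $b^H_y$ is defined on all pairs. In terms of Edmonds' linear program, $y$ encodes the vertex prices $(1-y_v)/2$ and the odd-set prices $y_B$, and $b^H_y(e)$ is twice the amount by which the constraint of $e$ is violated.

\begin{lemma}\label{lem:dual}
Let $\rho=\rho^H$ and $z=z^H$.
\begin{enumerate}
\item[(a)] Every edge $e\in H$ lies inside a blossom or has $z(e)\le0$. Hence $b^H_z(e)=-z(e)_-$, and if $z(e)>0$ then $e$ lies inside a heavy blossom.
\item[(b)] If $y$ is admissible and $M$ is any matching on $V$, with exposed set $U$, then $\Sigma^H(y)\le y(U)+b^H_y(M)$. Equality holds if $M$ is a maximum matching of $H$.
\item[(c)] A random maximum matching of $H$ with exposure vector $\rho$ uses only edges with $b^H_z(e)=0$. Moreover $\Sigma^H(z)=\ip{\psi(\rho)}{\rho}$.
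\item[(d)] Let $\hz$ be obtained from $z$ by setting it to zero on $k$ blossoms. Then every matching $M$ on $V$ satisfies
\[
b^H_{\hz}(M)\ge 2\bigl(|M|-\nu(H)\bigr)-\frac{4\nu(H)}L-k .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) An edge that is not inside a blossom either joins $A(H)$ to $D(H)$ or avoids $D(H)$. In both cases $z(e)\le0$ by the definition of $z$.

(b) We have $y(U)+b^H_y(M)=\sum_P c_Py_P$, where $c_P$ counts the vertices of $P$ not matched inside $P$. For a single vertex, $c_P=1$. For a blossom, $y_P\ge0$ and $c_P\ge1$ by parity. For a maximum matching of $H$, every $c_P$ is $1$.

(c) An edge of such a matching lies in a blossom, lies in $C(H)$, or carries flow in an assignment for $\rho$. In the last case $z(e)=0$ by Lemma~\ref{lem:rho}(b). Now take expectations in the equality of (b).

(d) Since $\sum_v(1-\rho_v)=2\nu(H)$ and $2/L\le1/2$,
\begin{equation}\label{eq:few}
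|\{v:\rho_v<2/L\}|\le4\nu(H).
\end{equation}
For $t\ge0$, the quantity $t(1-\psi(t))$ is at most $1/L$, and it vanishes for $t\ge2/L$. So (c) gives $\Sigma^H(\hz)\ge n-2\nu(H)-4\nu(H)/L-k$. Apply (b) with $\hz(U)\le n-2|M|$.
\end{proof}

Let $\varphi(t)=\int_0^t\psi$ and $\Phi(H)=\sum_v\varphi(\rho^H_v)$. The difference $\varphi(t)-(t-\frac3{2L})$ lies in $[0,\frac3{2L}]$ for $t\ge0$, and vanishes for $t\ge2/L$. By \eqref{eq:few},
\begin{equation}\label{eq:range}
0\le\Phi(H)-\Bigl(n-2\nu(H)-\frac{3n}{2L}\Bigr)\le\frac{6\nu(H)}L .
\end{equation}

\begin{lemma}[Movement]\label{lem:move}
If $K\subseteq H$, then $\norm{z^H-z^K}_2^2\le24L\,(\Phi(K)-\Phi(H))$.
\end{lemma}
\begin{proof}
Write $\rho,z$ for the vectors of $K$, and $\rho',z'$ for those of $H$. Put $\Delta=z'-z$ and $\omega_v=|(z'_v)_+-(z_v)_+|$. Let $M$ be a random maximum matching of $K$ with exposure vector $\rho$ and exposed set $U$. Define
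\[
S=\sum_{v\in U}(z'_v)_-+\sum_{e\in M}z'(e)_- .
\]

\emph{The potential drop controls $\omega$ and $S$.} Since $M\subseteq H$, parts (a)--(c) of Lemma~\ref{lem:dual} for $H$ give
\[
\ip{\psi(\rho')}{\rho'}=\Sigma^H(z')\le\E\bigl[z'(U)+b^H_{z'}(M)\bigr]=\ip{\psi(\rho')}{\rho}-\E S .
\]
The function $\varphi$ is convex with $L$-Lipschitz derivative, so
$\varphi(t)\ge\varphi(t')+\psi(t')(t-t')+\frac1{2L}(\psi(t)-\psi(t'))^2$.
Summing over vertices,
\begin{equation}\label{eq:drop}
\Phi(K)-\Phi(H)\ge\E S+\frac{\norm\omega_2^2}{2L}.
\end{equation}

\emph{These control $\Delta$.} If two reals satisfy $s=t\ge0$ or $s+t\le0$, then
\begin{equation}\label{eq:neg}
(s_+-t_+)_+\le t_-\le(s_+-t_+)_++(s+t)_- .
\end{equation}
Indeed, for $t\ge0$ the first two terms are zero, and for $t<0$ we have $t_-=s+(s+t)_-$.

Let $e=uv\in M$. By Lemma~\ref{lem:dual}(a), inequality \eqref{eq:neg} applies to both $(z_u,z_v)$ and $(z'_u,z'_v)$. Also $z(e)_-=0$, by Lemma~\ref{lem:dual}(c) for $K$. Hence $|(z'_v)_--(z_v)_-|\le\omega_u+\omega_v+z'(e)_-$, and so
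\[
|\Delta_v|\le\omega_u+2\omega_v+z'(e)_- .
\]
The same holds with $u$ and $v$ exchanged. Cauchy--Schwarz and $z'(e)_-\le2$ give
\[
\Delta_u^2+\Delta_v^2\le12(\omega_u^2+\omega_v^2)+24\,z'(e)_- .
\]
If $v\in U$, then $z_v\ge0$, so $\Delta_v^2\le2\omega_v^2+2(z'_v)_-$. Altogether $\norm\Delta_2^2\le12\norm\omega_2^2+24S$. Take expectations and compare with \eqref{eq:drop}.
\end{proof}

\subsection{Tracking blossoms in a sparse graph}

Let $K\subseteq H$. A blossom of $K$ \emph{survives} in $H$ if it is contained in $D(H)$, and is \emph{broken} otherwise. A surviving blossom is connected, so it lies inside one blossom of $H$.

\begin{lemma}\label{lem:break}
Let $K\subseteq H$ and $\sigma\in\Q(K)$. Some $\sigma'\in\Q(H)$ satisfies $\sigma'\le\sigma$ and vanishes on every broken blossom.
\end{lemma}
\begin{proof}
By convexity we may assume that $\sigma$ comes from a single maximum matching of $K$. Insert the edges of $H\setminus K$ one at a time, and keep the matching maximum by augmenting. The exposed set only shrinks. Let $v$ be exposed at the end, and hence throughout. It suffices to show that the blossom of $v$ survives each insertion.

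Let $B$ be the blossom of $v$ in an intermediate graph $J$, and let $e$ be the next edge. If $\nu(J+e)=\nu(J)$, then $D(J)\subseteq D(J+e)$. Otherwise the augmented matching $M$ contains $e$, and $M-e$ is a maximum matching of $J$ that exposes $v$. By Fact~\ref{fact:ge}, it contains a perfect matching of $B-v$. For any $w\in B$, replace this part of $M$ by a perfect matching of $B-w$. The result is a maximum matching of $J+e$ that exposes $w$. So $B\subseteq D(J+e)$.
\end{proof}

\begin{lemma}[Sparsification]\label{lem:sparse}
For every $H$ and $\sigma\in\Q(H)$, there is $K\subseteq H$ with at most $4n$ edges such that $\sigma\in\Q(K)$, and $K$ has the same matching number, blossoms, and vectors $\rho$ and $z$ as $H$.
\end{lemma}
\begin{proof}
Keep a perfect matching of $C(H)$ and an edge-minimal factor-critical spanning subgraph of each blossom. These have at most $\frac32n$ edges in total. Also keep the supports of an assignment for $\rho^H$ and an assignment for $\sigma$. By cancelling cycles in the contracted bipartite graph, each support can be chosen to have at most $n$ edges.

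For these two assignments, the construction in Lemma~\ref{lem:assign} can be carried out inside $K$. So $\nu(K)=\nu(H)$ and $\rho^H,\sigma\in\Q(K)\subseteq\Q(H)$. It follows that $\rho^K=\rho^H$, and then $D(K)=D(H)$ by Lemma~\ref{lem:rho}(d). Each blossom of $H$ is connected in $K$, so the blossoms agree. By Lemma~\ref{lem:rho}(b), each vertex of $A(H)$ keeps a neighbor in $D(H)$ with the largest value of $\rho^H$. Hence $A(K)=A(H)$ and $z^K=z^H$.
\end{proof}

A \emph{state} is a pair $(K,W)$, where $K$ is a graph with at most $4n$ edges and $W\subseteq V$ is a set of tracked vertices. We require that $W$ contain every heavy blossom of $K$, and that every vertex of $W$ lie in a blossom with at least three vertices. The \emph{bins} of the state are the nonempty sets $B\cap W$, where $B$ is a blossom. Define the \emph{shortfall}
\[
\Xi(K,W)=\min_{\sigma\in\Q(K)}\ \sum_{v\in W}(1-L\sigma_v)_+ .
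\]

\begin{algo}[$\Insert(K,W,F)$, for a state $(K,W)$ and an edge set $F$]\label{alg:insert}\leavevmode
\begin{enumerate}
\item Let $H=K\cup F$.
\item Let $X^-$ be the set of vertices of $W$ whose blossom in $K$ is broken in $H$.
\item Let $X^+$ be the set of vertices that lie in a heavy blossom of $H$ and not in $W\setminus X^-$.
\item Let $W'=(W\setminus X^-)\cup X^+$, and let $\sigma\in\Q(H)$ attain $\Xi(H,W')$.
\item Obtain $K'$ from $H$ and $\sigma$ by Lemma~\ref{lem:sparse}. Return $(K',W')$.
\end{enumerate}
\end{algo}

The output is again a state. Each old bin either lies in $X^-$, or is disjoint from $X^-$ and contained in a new bin. In the second case we say that it survives, and that it is \emph{absorbed} if the new bin is strictly larger. Each new bin is a disjoint union of surviving bins and vertices of $X^+$.

We record a sequence of calls in a \emph{history forest}. Each call creates a new leaf for every vertex of $X^+$. A new bin that equals a surviving bin keeps its node. Any other new bin gets a new node, whose children are the surviving bins and new leaves that make it up. A bin that meets $X^+$ is a whole heavy blossom, so every internal node has at least two children.

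\begin{proposition}\label{prop:stable}
Let $M_0$ be a matching of $G$ with $|M_0|\ge(1-8/L)\nu^*$. Start from the state $(M_0,\emptyset)$ and make any sequence of calls to $\Insert$ with edges of $G$. Then $\nu(K)$ never decreases, and, summing over the calls,
\[
\sum\norm{z^{K'}-z^K}_2^2\le528\,\nu^*,\qquad \sum|X^-|\le16\,\nu^*,\qquad \sum|X^+|\le19\,\nu^* .
\]
The history forest has at most $38\nu^*$ nodes, and at most $19\nu^*$ bins are absorbed.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:sparse}, $K'$ and $H$ have the same $\nu$, $z$ and $\Phi$. So $\nu(K)$ never decreases, and its total increase is at most $8\nu^*/L$. By \eqref{eq:range}, the total decrease of $\Phi$ is at most $(16+6)\nu^*/L$. Lemma~\ref{lem:move} gives the first sum.

Consider one call, and let $\sigma_0$ attain $\Xi(K,W)$. Lemma~\ref{lem:break} gives $\sigma'\in\Q(H)$ that vanishes on $X^-$ and satisfies $\sigma'\le\sigma_0$. In particular $\norm{\sigma_0-\sigma'}_1=2(\nu(H)-\nu(K))$. Apply Lemma~\ref{lem:rho}(c) to $\sigma'$ with $\theta=1/L$ to get $\tau$. Then $(1-L\tau_v)_+$ is zero on $X^+$, and is at most $(1-L\sigma'_v)_+$ everywhere. The graph $K'$ keeps a minimizer for $\Xi(H,W')$, so
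\begin{align*}
\Xi(K',W')=\Xi(H,W')&\le\sum_{v\in W\setminus X^-}(1-L\sigma'_v)_+
=\sum_{v\in W}(1-L\sigma'_v)_+-|X^-|\\
&\le\Xi(K,W)+2L\bigl(\nu(K')-\nu(K)\bigr)-|X^-| .
\end{align*}
The shortfall starts at zero and is nonnegative. Summing gives $\sum|X^-|\le2L\cdot8\nu^*/L=16\nu^*$.

A blossom $B$ with at least three vertices contains a matching of size at least $|B|/3$, so $|W|\le3\nu^*$ in every state. Since $|W'|=|W|-|X^-|+|X^+|$, we get $\sum|X^+|\le19\nu^*$. This sum is the number of leaves of the history forest, which has no more internal nodes than leaves. Each absorption gives an internal node its parent, and this happens at most once per node.
\end{proof}

\section{Approximate maximum cardinality matching}\label{sec:mcm}

Section~\ref{ssec:tools} recalls two one-pass subroutines. Section~\ref{ssec:halve} combines them with Algorithm~\ref{alg:insert} to halve the error of a given matching. Section~\ref{ssec:proof} deduces Theorem~\ref{thm:main}.

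\subsection{Additional tools}\label{ssec:tools}

The first tool is the weighted matching algorithm of \cite{FKMSZ05}, with a dual solution made explicit.

\begin{lemma}[Greedy cover]\label{lem:cover}
Given a stream of edges with real weights $w(e)$, one pass and $O(n)$ space suffice to find a matching $N$ and $p\in\R^V_{\ge0}$ such that $p(e)\ge w(e)$ for every edge and $\norm p_1\le8w(N)$.
\end{lemma}
\begin{proof}
Start with $N=\emptyset$ and $p=0$. Accept an arriving edge $e$ if $w(e)$ is more than twice the total weight of the edges of $N$ that meet it. In that case replace those edges by $e$, and add $2w(e)$ to $p$ at both ends of $e$. Whether or not $e$ is accepted, $p(e)\ge w(e)$ from then on. Each acceptance adds $4w(e)$ to $\norm p_1$ and at least $w(e)/2$ to $w(N)$.
\end{proof}

The second is cycle cancelling, as used in \cite[Section 4.2]{AJJST22}.

\begin{lemma}[Cycle cancelling]\label{lem:cc}
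Given a stream of edges with values $x_e\ge0$, one pass and $O(n)$ space suffice to find $\tx\ge0$, supported on at most $2n$ of these edges, with $\sum_{e\ni v}\tx_e=\sum_{e\ni v}x_e$ for every $v$.
\end{lemma}
\begin{proof}
View an edge $uv$ with $u<v$ as joining a left copy of $u$ to a right copy of $v$. Keep a forest in this bipartite graph. When a new edge closes a cycle, alternately add and subtract the same amount around the cycle until some value reaches zero, and drop that edge. No weighted degree changes.
\end{proof}

\subsection{Halving the error}\label{ssec:halve}

Relative to a state $(K,W)$, an edge of $G$ is \emph{outer} if it has an endpoint outside $W$. It is \emph{inner} if both ends are in one bin, and \emph{crossing} if its ends are in two different bins.

The algorithm keeps a function $a$ on pairs of vertices, and gives edge $e$ the weight $\exp(\eta a(e))$. The function is stored implicitly, as explained in Section~\ref{ssec:proof}.

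\begin{algo}[$\Halve(M_0,\delta)$]\label{alg:halve}
The input is a power of two $\delta\le1/4$ and a $(1-2\delta)$-approximate matching $M_0$. Set
\[
L=\frac4\delta,\qquad \eta=\min\bigl\{L,\lceil\sqrt{1+\ln m}\,\rceil\bigr\},\qquad T=\frac{30000\,\eta}\delta .
\]
Start with $(K,W)=(M_0,\emptyset)$ and $a\equiv-(\ln m)/\eta$. Perform the following round $T$ times, and then return a maximum matching of $K$.
\begin{enumerate}
\item Let $z=z^K$. In one pass, do three things.
\begin{enumerate}
\item Compute $d_v=\sum_{e\in E:\,v\in e}\exp(\eta a(e))$ for every $v$.
\item Apply Lemma~\ref{lem:cover} to the outer edges, with weights $z(e)-1/\eta$, to get $N$ and $p$.
\item Build a matching $N^\times$ of crossing edges. Accept an edge if neither end is in $V(N^\times)$ and at least one of its two bins is disjoint from $V(N^\times)$.
\end{enumerate}
\item Let $q_v=\eta^{-1}\ln\max\{1,d_v/2\}$ and $\bar a(e)=a(e)-q(e)$.
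\item In a second pass, apply Lemma~\ref{lem:cc} to the outer edges, with values
\[
x_e=\exp\bigl(\eta\,(\bar a(e)+z(e)-p(e))\bigr),
\]
to get $\tx$.
\item Let $F=N\cup N^\times\cup\supp\,\tx$ and $(K',W')=\Insert(K,W,F)$, with $H$, $X^-$ and $X^+$ as in that call. Put $z'=z^H$ and $\Delta=z'-z$.
\item Obtain $\hz$ from $z'$ by setting it to zero on every blossom of $H$ that meets $V(N^\times)$. Let
\[
r_v=2\eta\Delta_v^2+2\cdot\mathbf 1\bigl[v\in X^-\cup X^+\cup V(N^\times)\bigr].
\]
\item Let $g(e)=b^H_{\hz}(e)-p(e)-r(e)$ and $a'=\bar a+g$. Replace $(K,W,a)$ by $(K',W',a')$.
\end{enumerate}
\end{algo}

We will bound every error in a round by a multiple of $\norm r_1$. We first bound the sum of these quantities.

\begin{lemma}\label{lem:total}
Summed over all rounds, $\sum\norm r_1\le1300\,\eta\nu^*$.
\end{lemma}
\begin{proof}
In a given round, at most $|X^-|$ edges of the matching $N^\times$ meet $X^-$. Any other edge of $N^\times$ joins two surviving bins. These lie in $D(H)$ and are adjacent in $H$, so they lie in one new bin and both are absorbed. Charge the edge to a bin that it was the first to touch. No bin is charged twice, so Proposition~\ref{prop:stable} gives $\sum|N^\times|\le(16+19)\nu^*$. By the same proposition,
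\[
\sum\norm r_1\le2\eta\cdot528\,\nu^*+2(16+19+70)\,\nu^*\le1300\,\eta\nu^* .\qedhere
\]
\end{proof}

Fix a maximum matching $M^*$ of $G$, for the analysis only, and define
\[
\Psi(a)=\frac1\eta\sum_{e\in E}\exp(\eta a(e))-a(M^*).
\]
Since $\exp(t)\ge t$, we always have $\Psi(a)\ge0$.

\begin{lemma}[One round]\label{lem:round}
In every round:
\begin{enumerate}
\item[(a)] $g(e)\le0$ for inner and crossing edges, and $g(e)\le\frac5{4\eta}$ for outer edges;
\item[(b)] $g(M^*)\ge2(\nu^*-\nu(K'))-\delta\nu^*-10\norm r_1$;
\item[(c)] $\Psi(a')\le\Psi(a)+12\norm r_1-g(M^*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every pair $e$ satisfies $\eta\Delta(e)^2\le r(e)$. For the outer edges just stored, more is true:
\begin{equation}\label{eq:stored}
z'(e)+\eta\Delta(e)^2\le r(e)\qquad\text{for every outer edge } e\in F .
\end{equation}
This is clear if $z'(e)\le0$. Otherwise $e$ lies in a heavy blossom of $H$, by Lemma~\ref{lem:dual}(a). It has an endpoint outside $W$, which must then be in $X^+$, and the indicator term of $r$ pays for $z'(e)\le2$.

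\medskip
(a) Let $e$ be inner or crossing. If $e$ meets $X^-\cup V(N^\times)$, then $b^H_{\hz}(e)\le2\le r(e)$. Otherwise the bins of its ends survive. If $e$ is inner, it then lies in a blossom of $H$. If $e$ is crossing, it was rejected because both its bins meet $V(N^\times)$, so $\hz$ vanishes at both its ends. In either case $b^H_{\hz}(e)=0$. Thus $g(e)\le0$.

Now let $e$ be outer. Since $\hz\le z'$, and $z'\ge0$ on blossoms, we have $b^H_{\hz}(e)\le z'(e)=z(e)+\Delta(e)$. Therefore
\begin{equation}\label{eq:outer}
g(e)\le\bigl(z(e)-p(e)\bigr)+\bigl(\Delta(e)-\eta\Delta(e)^2\bigr).
\end{equation}
The first term is at most $1/\eta$ by Lemma~\ref{lem:cover}, and the second is at most $1/(4\eta)$.

\medskip
(b) For $e\in N$, inequality \eqref{eq:stored} gives
\[
z(e)-\tfrac1\eta=z'(e)-\Delta(e)-\tfrac1\eta\le z'(e)+\eta\Delta(e)^2\le r(e).
\]
As $N$ is a matching, Lemma~\ref{lem:cover} yields $\norm p_1\le8\norm r_1$. The number of blossoms set to zero in $\hz$ is at most $|V(N^\times)|\le\norm r_1$. Now use $g(M^*)\ge b^H_{\hz}(M^*)-\norm p_1-\norm r_1$ and Lemma~\ref{lem:dual}(d), with $4/L=\delta$ and $\nu(H)=\nu(K')\le\nu^*$.

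\medskip
(c) First consider the change from $a$ to $\bar a$. An edge $uv$ loses at least a $1-\exp(-\eta q_u)$ fraction of its weight, and likewise for $v$, so it loses at least the average of the two fractions. The total weight therefore falls by at least
\[
\frac12\sum_v d_v\bigl(1-\exp(-\eta q_v)\bigr)=\sum_v(d_v/2-1)_+\ge\eta\norm q_1 .
\]
Meanwhile $a(M^*)$ falls by at most $\norm q_1$. Hence $\Psi(\bar a)\le\Psi(a)$. Under $\bar a$, every vertex has weighted degree at most $2$. Since $z(e)-p(e)\le1/\eta$ on outer edges, every vertex has degree at most $2\exp(1)<6$ under $x$, and so also under $\tx$.

Next consider the change from $\bar a$ to $a'$. By (a), inner and crossing edges do not gain weight. For outer edges we use
\[
\exp(s-s^2)\le1+s+s^2\qquad(s\in\R).
\]
For $s\le1$ this follows from $\exp(s)\le1+s+s^2$, and for $s>1$ the left side is below $1$. With $s=\eta\Delta(e)$, inequality \eqref{eq:outer} gives
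\[
\exp(\eta a'(e))\le x_e\exp(s-s^2)\le x_e\bigl(1+\eta\Delta(e)+\eta r(e)\bigr).
\]
On the other hand, $\exp(\eta\bar a(e))\ge x_e\exp(-\eta z(e))\ge x_e(1-\eta z(e))$. Subtracting and summing,
\begin{align*}
\frac1\eta\sum_{e\in E}\bigl(\exp(\eta a'(e))-\exp(\eta\bar a(e))\bigr)
&\le\sum_{e\text{ outer}}x_e\bigl(z'(e)+r(e)\bigr)\\
&=\sum_e\tx_e\bigl(z'(e)+r(e)\bigr)
\le2\sum_e\tx_e\,r(e)\le12\norm r_1 .
\end{align*}
The equality holds because $z'+r$ is a vector on vertices, and $x$ and $\tx$ have the same degrees. The next step is \eqref{eq:stored}, and the last is the degree bound. Finally, $a'(M^*)-\bar a(M^*)=g(M^*)$.
\end{proof}

\begin{proposition}\label{prop:halve}
Algorithm~\ref{alg:halve} returns a $(1-\delta)$-approximate matching.
\end{proposition}
\begin{proof}
Suppose not. Since $\nu(K)$ never decreases, $\nu(K')<(1-\delta)\nu^*$ in every round. Lemma~\ref{lem:round}(b) and Lemma~\ref{lem:total} then give, summing over rounds,
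\begin{equation}\label{eq:gain}
\sum g(M^*)\ge T\delta\nu^*-13000\,\eta\nu^*=17000\,\eta\nu^* .
\end{equation}
If $\eta=L$, then Lemma~\ref{lem:round}(a) gives
\[
\sum g(M^*)\le T\cdot\tfrac5{16}\delta\nu^*=9375\,\eta\nu^* .
\]
Otherwise $\eta^2\ge1+\ln m$, so $\Psi$ starts at $(1+\nu^*\ln m)/\eta\le\eta\nu^*$. Since $\Psi$ stays nonnegative, Lemma~\ref{lem:round}(c) and Lemma~\ref{lem:total} give
\[
\sum g(M^*)\le\eta\nu^*+12\cdot1300\,\eta\nu^*=15601\,\eta\nu^* .
\]
Both cases contradict \eqref{eq:gain}.
\end{proof}

\subsection{Proof of the main theorem}\label{ssec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In one pass, count the edges and compute a maximal matching, which is $\frac12$-approximate. Then run Algorithm~\ref{alg:halve} with $\delta=2^{-j}$ for $j=2,\dots,\lceil\log_2\eps^{-1}\rceil$, giving each run the output of the previous one. By Proposition~\ref{prop:halve}, the last matching is $(1-\eps)$-approximate.

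\emph{Passes.} Run $j$ makes $2T=O(2^j\min\{2^j,\sqrt{\log n}\})$ passes. These bounds grow geometrically, so the total is $O(\eps^{-1}\min\{\eps^{-1},\sqrt{\log n}\})$.

\emph{Space.} The graphs $K$, $F$ and $H$ have $O(n)$ edges, and a round uses a constant number of vectors on $V$. It remains to store $a$. We keep a number $\alpha_v$ for each vertex and a number $\gamma_B$ for each internal node $B$ of the history forest, such that
\begin{equation}\label{eq:repr}
a(uv)=\alpha_u+\alpha_v-\sum_{B\ni u,v}\gamma_B .
\end{equation}
Initially $\alpha_v=-(\ln m)/(2\eta)$. A blossom of $H$ with more than one vertex and $\hz_B>0$ is heavy, so it is a bin of the new state. A round therefore preserves \eqref{eq:repr} if it adds $\hz-p-q-r$ to $\alpha$, and adds $2\hz_B$ to $\gamma_B$ for each heavy blossom $B$ of $H$. By Proposition~\ref{prop:stable}, the history forest of a run has $O(n)$ nodes. Only the matching is carried from one run to the next.

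Appendix~\ref{app} covers working space, running time and precision.
\end{proof}

\appendix
\section{Implementation in linear space}\label{app}

Since $\eps\ge1/n$, we have $L,\eta=O(n)$ and $T=O(n^2)$. Every stored graph has $O(n)$ edges. On such graphs, maximum matchings \cite{Edm65}, minimum cuts, and minimum-cost flows with polynomially bounded integer data can be found in polynomial time and $O(n)$ words by augmenting-path algorithms. We reduce all computation on stored graphs to these tasks.

\medskip\noindent
\textbf{Blossoms.}
A vertex $v$ is in $D(H)$ exactly when $\nu(H-v)=\nu(H)$. Factor-criticality can be tested in the same way, so the minimal subgraphs in Lemma~\ref{lem:sparse} can be found by deleting edges one at a time.

\medskip\noindent
\textbf{The vector $\rho^H$.}
For a family $\mathcal X$ of blossoms, let $V(\mathcal X)$ be their union and $\Gamma(\mathcal X)$ their set of neighbors in $A(H)$. An assignment for $\rho=\rho^H$ shows that
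\[
|\mathcal X|-|\Gamma(\mathcal X)|\le\rho(V(\mathcal X)).
\]
By Lemma~\ref{lem:rho}(b), equality holds for the family $\mathcal X_\theta$ of blossoms with $\rho>\theta$. This has two consequences. First, each level set of $\rho$ has an integer sum, so every entry of $\rho$ is a fraction with denominator at most $n$. Second, $\mathcal X_\theta$ is the unique minimal maximizer of
\[
|\mathcal X|-|\Gamma(\mathcal X)|-\theta\,|V(\mathcal X)|,
\]
and so can be found by a minimum cut computation. Trying all $O(n^2)$ such fractions $\theta\in[0,1]$ determines $\rho$ and $z^H$ exactly. By Lemma~\ref{lem:rho}(b), an assignment for $\rho$ splits over the level sets. On each one it is found by a flow computation with a common denominator at most $n$.

\medskip\noindent
\textbf{The shortfall.}
Suppose a blossom $B$ receives flow $\phi$. It is optimal to spread the exposure $1-\phi$ evenly over $B\cap W'$, or over $B$ if that set is empty. The blossom then contributes $(|B\cap W'|-L+L\phi)_+$ to the shortfall. This is convex and piecewise linear in $\phi$. After scaling flows by $L$, finding a minimizer for $\Xi(H,W')$ is a minimum-cost flow problem with integer data of size $O(n)$.

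\medskip\noindent
\textbf{Evaluating weights.}
One bottom-up traversal of the history forest finds the nodes that contain both ends of an edge. So \eqref{eq:repr} is evaluated in $O(n)$ time and space.

\medskip\noindent
\textbf{Precision.}
The computations above are exact. Proposition~\ref{prop:stable} and Lemma~\ref{lem:total} hold whichever outer edges are stored, so rounding elsewhere does not affect them.

Let $\xi=n^{-c}$ for a large constant $c$. Round the weights given to Lemma~\ref{lem:cover} up to multiples of $\xi$. Round every exponential, logarithm, and coefficient in \eqref{eq:repr} to a multiple of $\xi$, with error at most $\xi$. The algorithms of Lemmas~\ref{lem:cover} and~\ref{lem:cc} then run exactly on their rounded inputs.

Step 2 of Algorithm~\ref{alg:halve} and Lemma~\ref{lem:round}(a) keep every edge weight at most $2\exp(5/4)$, and hence below $8$ after rounding. Each stored coefficient changes by at most $\poly(n)$ per round, so all numbers fit in $O(1)$ words. With the weights bounded, rounding changes each inequality of Lemma~\ref{lem:round} by at most $n^{O(1)}\xi$, where the exponent does not depend on $c$. The lemma is applied in each round to the function $a$ that is actually stored, so these errors only add. For large $c$, their total effect on the proof of Proposition~\ref{prop:halve} is less than $1$. The two sides of each contradiction there differ by more than $1000$, so the proof is unaffected.

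\end{document}
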